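\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand*{\Otilde}{\widetilde{O}}
\newcommand*{\A}{\mathcal{A}}
\newcommand*{\C}{\mathcal{C}}
\newcommand*{\Sets}{\mathcal{S}}
\newcommand*{\poly}{\mathsf{poly}}
\newcommand*{\tr}{\mathrm{tr}}
\newcommand*{\In}{\mathrm{in}}
\newcommand*{\Out}{\mathrm{out}}

\begin{document}

\title{Exact Distance Oracles with Polynomial Sensitivity and Sublinear Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Exact Distance Oracles with Polynomial Sensitivity}
\institute{}
\maketitle

\begin{abstract}
A \emph{distance sensitivity oracle} with sensitivity $f$ ($f$-DSO) stores an $n$-vertex graph $G$ so that, given two vertices $s,t$ and a set $F$ of at most $f$ failed edges or vertices, it can report the distance from $s$ to $t$ in $G-F$.

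We show that for every $\delta>0$ there is a $\gamma>0$ such that every directed graph with non-negative real weights has an \emph{exact} $f$-DSO with sensitivity $f=n^{\gamma}$, space $O(n^{7+\delta})$, and query time $O(n^{\delta})$. The oracle is deterministic and is built in polynomial time. For edge failures in undirected graphs, the space is $O(n^{5+\delta})$. For $f=n^{o(1)}$, one can have $n^{o(1)}$ query time within the same space.

All earlier exact oracles need superpolynomial space or at least linear query time once $f\ge\log n$, even in undirected, unweighted graphs. The oracles that were known to be fast in this range have at best a large constant stretch.

As in the oracle of Weimann and Yuster [TALG 2013], we cut the replacement path at pivots. Our pivots, however, depend on the failures. They are selected by iterative reweighting inside a search tree over all vertex pairs. The construction also yields a restoration lemma for directed graphs.
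\end{abstract}

\section{Introduction}
\label{sec:intro}

When some links or routers of a network go down, one would like to know the new distances without running a shortest-path algorithm on the whole network. An \emph{$f$-distance sensitivity oracle} ($f$-DSO) preprocesses a graph $G$ with $n$ vertices and $m$ edges for this task. A query is a triple $(s,t,F)$, where $F$ consists of at most $f$ edges or vertices, and asks for the \emph{replacement distance} $d_{G-F}(s,t)$. The number $f$ is the \emph{sensitivity}. An oracle that may overestimate by a factor $\sigma$ has \emph{stretch} $\sigma$, and it is \emph{exact} if $\sigma=1$. There are two trivial solutions: a table of all answers takes space $n^{\Theta(f)}$, and Dijkstra's algorithm takes time $\Otilde(m)$ per query.\footnote{The notation $\Otilde(\cdot)$ hides a fixed power of $\log n$. Logarithms are binary.} The basic question of the area is for how many failures one can have polynomial space and fast queries at the same time.

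For one failure~\cite{BK09,DTCR08} and for two failures~\cite{DP09}, there are exact oracles with $\Otilde(n^2)$ space and $\Otilde(1)$ query time. For more edge failures in undirected graphs, Duan and Ren~\cite{DR22} obtained space $O(fn^4)$ and query time $f^{O(f)}$, after $n^{O(f)}$ preprocessing time. Dey and Gupta~\cite{DG24} reduced the space to $O(f^4n^2\log^2(nW))$ for integer weights up to $W$, with query time $(f\log(nW))^{O(f^2)}$. In directed graphs, Weimann and Yuster~\cite{WY13} support $O(\log n/\log\log n)$ failures. The algebraic oracles of van den Brand and Saranurak~\cite{BS19} and of Karczmarz and Sankowski~\cite{KS23} allow any $f$, but they need small integer weights and spend at least linear time on each failure set. Thus no exact oracle with polynomial space and sublinear query time was known for $f=\log n$.

Approximate oracles long faced the same threshold. The $(1+\varepsilon)$-approximate oracles of Chechik, Cohen, Fiat, and Kaplan~\cite{CCFK17} and of Duan, Gu, and Ren~\cite{DGR21} have a factor $(\log n/\varepsilon)^{\Theta(f)}$ in their space. The starting point of this paper is the work of Bil\`o, Choudhary, Cohen, Friedrich, Krogmann, and Schirneck~\cite{BCCFKS23}, who ask for compact oracles that combine large sensitivity, low stretch, and non-trivial query time. They achieve stretch $2k-1$ in subquadratic space, but with $f=o(\log n/\log\log n)$ and superlinear query time. Oracles for larger $f$ first had stretch linear in $f$~\cite{CLPR12}. Length-constrained expanders have since led to constant stretch in undirected graphs~\cite{HLS24}. With space $\Otilde(\poly(f)\,n^{1+1/k})$ and query time $\Otilde(\poly(f)\,n^{1/k})$, Haeupler, Long, Roeyskoe, and Saranurak~\cite{HLRS26} obtain stretch $O(k^4)$ under edge failures, and Long~\cite{Long26} obtains stretch $O(k^6)$ under vertex failures.

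We show that, given polynomial space, large sensitivity and fast queries require no stretch at all. For every $\delta>0$, our oracle reports exact distances under $n^{\Omega(\delta^4)}$ edge and vertex failures in time $O(n^\delta)$. It works for directed graphs with real weights, takes space $O(n^{7+\delta})$, and has a deterministic polynomial-time construction. The price is the degree of the polynomial. Our oracle is much larger than the compact oracles above, and for constant $f$ in undirected graphs the bounds of~\cite{DG24,DR22} on space and query time remain better. We leave open whether near-quadratic space, or query time $\poly(f,\log n)$, is possible for large $f$.

\vspace*{.5em}
\noindent\textbf{Our techniques.}
Pivots are usually sampled uniformly and before the failures are known, so that they cut every path into pieces with few edges. We replace the number of edges by a measure on the edges that we are free to choose. Iterative reweighting gives a short list of measures such that, for one of them, each failure affects only a small fraction of the vertex pairs. We then recurse on the affected \emph{pairs}, rather than on the graph without the failure. The depth of this recursion does not depend on $f$.

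Several ingredients are borrowed. The reweighting is that of Clarkson~\cite{Cla95} and of Chazelle and Welzl~\cite{CW89}, and the pivot sets are $\varepsilon$-nets~\cite{HW87}. Preparing several versions of a structure so that the failures are harmless in one of them is the idea behind the high-degree hierarchy of Duan and Pettie~\cite{DP10}; see also~\cite{DGR21}. To reduce the space, we use packing and chaining as in discrepancy theory~\cite[Chapter~5]{Mat99}.

\vspace*{.5em}
\noindent\textbf{Other related work.}
The oracles in~\cite{BCCFKS23,WY13} rest on \emph{replacement path coverings}, families of subgraphs that preserve all replacement paths with at most $\ell$ edges. Karthik and Parter~\cite{KP21} derandomized these coverings and proved a lower bound on their size. Bil\`o, Choudhary, Cohen, and Schirneck~\cite{BCCS26} raised the lower bound to $\binom{\ell+f-1}{f}$, so an exponential dependence on $f$ is inherent in that approach. The \emph{restoration lemma} of Afek, Bremler-Barr, Kaplan, Cohen, and Merritt~\cite{ABKCM02} decomposes a replacement path into $O(f)$ original shortest paths and edges. It was refined by Bodwin and Wang~\cite{BW23}, but it holds only for edge failures in undirected graphs.

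\vspace*{.5em}
\noindent\textbf{Outline.}
Section~\ref{sec:overview} explains the approach and states the results, and Section~\ref{sec:prelims} fixes the notation. Section~\ref{sec:basic} presents an oracle whose space exponent grows as the query time decreases, first with randomization and then without. Section~\ref{sec:space} makes the exponent an absolute constant. The proofs of four auxiliary lemmas are in Appendix~\ref{app:proofs}.

\section{Overview}
\label{sec:overview}

Weimann and Yuster~\cite{WY13} sample $\Otilde(fn/\ell)$ pivots, which cut every replacement path into pieces with at most $\ell$ edges. They precompute these pieces in about $\ell^f$ subgraphs, and answer a query by a shortest-path computation on the pivots. Few pivots require a large $\ell$, while small space requires a small one.

We keep the last step and change the rest. Call an ordered pair of distinct vertices a \emph{demand}. Given a probability distribution $\mu$ on the edges, call a path \emph{light} if its edges have total probability at most a threshold $\theta$. A sample of $\Otilde(f/\theta)$ edges from $\mu$ cuts every replacement path into light pieces and sampled edges. For each demand we store, roughly, its shortest light path. If that path avoids $F$, it can stand in for any light piece with the same endpoints.

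The difficulty is that a single failed edge may lie on the stored paths of most demands. However, since the stored paths are light, the edges that serve more than a $1/\rho$ fraction of the demands have total probability $O(\theta\rho)$. We double the weight of these edges and start over. After $O(f\log n)$ rounds, every set $F$ has a round in which none of its edges serves more than a $1/\rho$ fraction. For each round and each edge that serves so few demands, we treat these demands recursively.

With $\rho=n^{2/h}$, the recursion has at most $h$ levels. A query reaches at most $hf^{h-1}$ of its nodes, and \emph{which} nodes it reaches depends only on $F$. Hence the pivots of these nodes work for all demands at once, including the demands formed by the pivots themselves. This is why the pieces need no further splitting.

In the following statements, weights are non-negative reals, and both edges and vertices may fail unless we say otherwise.

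\begin{theorem}
\label{thm:basic}
Let $G$ be a weighted directed graph, and let $f$ and $h\le\log n$ be positive integers. There are exact $f$-DSOs for $G$ with space $n^{h+2}\cdot O(f\log n)^h$, preprocessing time $n^{O(h)}$, and the following guarantees.
\begin{enumerate}
\item (Randomized.) The query time is $\Otilde(f^{2h+3}n^{4/h})$. With high probability over the preprocessing, all queries are answered correctly.
\item (Deterministic.) The query time is $\Otilde(f^{4h+3}n^{8/h})$.
\end{enumerate}
\end{theorem}

For example, the randomized oracle with $h=9$ has sublinear query time for all $f\le n^{1/40}$.

Only the pivots are random, not the stored paths. The correctness of the oracle therefore implies a structural statement: although there can be $n^{\Omega(f)}$ replacement paths, each is made of a few members of one small family. We use this statement to remove the randomness.

\begin{theorem}
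\label{thm:restoration}
For $G$, $f$, and $h$ as above, one can deterministically compute in time $n^{O(h)}$ a family of $n^{h+1}\cdot O(f\log n)^h$ paths with the following property. Whenever $|F|\le f$ and $t$ is reachable from $s$ in $G-F$, some shortest $s$-$t$-path in $G-F$ is a concatenation of $\Otilde(f^{h+1}n^{2/h})$ paths of the family.
\end{theorem}

The space in Theorem~\ref{thm:basic} grows by a factor $n$ per level, because a demand enters one subproblem for each edge of its path. Many of these subproblems should be nearly equal, since two replacement paths that run in the same direction can separate and rejoin only $2f$ times. Shortest light paths need not have this property. Theorem~\ref{thm:restoration} lets us enforce a version of it, and we can then share subproblems among the edges. This gives our main result.

\begin{theorem}
\label{thm:main}
There is a constant $c>0$ such that the following holds for every $0<\delta\le1$, which may depend on $n$.
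\begin{enumerate}
\item If $f\log n\le n^{c\delta^4}$, every weighted directed graph has a deterministic exact $f$-DSO with space $O(n^{7+\delta})$, query time $O(n^\delta)$, and preprocessing time $n^{O(1/\delta^2)}$.
\item If $f\log n\le n^{c\delta^2}$, every weighted undirected graph has a deterministic exact $f$-DSO for edge failures with space $O(n^{5+\delta})$, query time $O(n^\delta)$, and preprocessing time $n^{O(1)}$.
\end{enumerate}
\end{theorem}

Choosing the smallest admissible $\delta$ gives the following.

\begin{corollary}
For $f=n^{o(1)}$, every weighted directed graph has an exact $f$-DSO with space $n^{7+o(1)}$ and query time $n^{o(1)}$. For edge failures in undirected graphs, the space is $n^{5+o(1)}$, the query time is $2^{O(\sqrt{\log n\,\log(f\log n)})}$, and the preprocessing time is polynomial.
\end{corollary}

\section{Preliminaries}
\label{sec:prelims}

\textbf{Graphs and failures.}
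The input $G=(V,E)$ is a simple graph with $n\ge4$ vertices and weights $w\colon E\to\mathbb{R}_{\ge0}$. Weights are only added and compared. Space is counted in words, and a word holds a vertex, an address, or a sum of weights. Dictionaries are sorted arrays.

In a directed graph, vertex failures reduce to edge failures. Split each vertex $v$ into an edge $(v^-,v^+)$ of weight zero, replace each edge $(u,v)$ by $(u^+,v^-)$, and ask for the distance from $s^-$ to $t^+$. This doubles $n$ and affects none of our bounds. An undirected graph with vertex failures can first be made directed, which at most doubles $f$. From now on, only edges fail and $1\le f\le m$. The graph may be directed or undirected unless we specify which.

\vspace*{.5em}
\noindent\textbf{Replacement paths.}
A \emph{walk} may repeat vertices, and a \emph{path} may not. We write $P[u..v]$ for the subpath of $P$ from $u$ to $v$. To break ties, we give the $i$-th edge $e_i$ the length $w(e_i)+\eta2^i$ for a sufficiently small $\eta>0$. The preprocessing does this symbolically, by comparing the two terms lexicographically. We write $|Q|$ for the resulting \emph{length} of a walk $Q$, and $w(Q)$ for its original \emph{weight}. Then $|Q|\le|Q'|$ implies $w(Q)\le w(Q')$, all edges have positive length, and different paths with the same endpoints have different lengths.

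If $t$ is reachable from $s$ in $G-F$, the shortest $s$-$t$-walk in $G-F$ is thus a unique path $P(s,t,F)$. The paths $P(s,t,F)$ with $|F|\le f$ are the \emph{replacement paths}. There are at most $n^2(m+1)^f$ of them. The subpath of $P(s,t,F)$ from $a$ to $b$ is $P(a,b,F)$.

\vspace*{.5em}
\noindent\textbf{Bases.}
A family $\A$ of paths is an \emph{$L$-basis} if every replacement path is a concatenation of at most $L$ members of $\A$. We may always assume $L\le n$. The single edges form an $n$-basis. An \emph{$(\A,L)$-walk} is any walk that is a concatenation of at most $L$ members of $\A$.

\vspace*{.5em}
\noindent\textbf{Light paths and nets.}
Given a positive integer $h\le\log n$, we set
\[
 \rho=\lceil n^{2/h}\rceil,\qquad \theta=\frac{1}{8f\rho},\qquad J=\lfloor 2f\log m\rfloor+1 .
\]
A \emph{measure} is a probability distribution $\mu$ on $E$ with full support. For a walk $Q$, let $\mu(Q)$ be the probability of its edge set. A path $P$ is \emph{$\mu$-light} if $\mu(P)\le\theta$. A set $X\subseteq E$ is a \emph{net} for $\mu$ if every replacement path that has no edge in $X$ is $\mu$-light.

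\section{Polynomial Space}
\label{sec:basic}

We describe the construction for an arbitrary $L$-basis $\A$, since Section~\ref{sec:space} needs this generality. For Theorems~\ref{thm:basic} and~\ref{thm:restoration}, the walks are built from the basis of single edges.

\subsection{Preprocessing}
\label{subsec:preprocessing}

Finding a shortest light path is a constrained shortest-path problem. We allow a factor $2$ in the measure, but no error in the length. The standard rounding for this problem then applies (cf.~\cite{Has92}).

\begin{lemma}
\label{lem:light}
Given a measure $\mu$ and a demand $(a,b)$, one can compute in time $\poly(n,|\A|)$ either the symbol $\bot$ or an $(\A,L)$-walk $Q$ from $a$ to $b$ with at most $2n$ edges and $\mu(Q)\le2\theta$. If $P$ is any $\mu$-light replacement path from $a$ to $b$, then the output is a walk $Q$ with $|Q|\le|P|$.
\end{lemma}

Let $D$ be a non-empty set of demands. We process it in rounds $j=1,\dots,J$, starting with $y_1(e)=1$ for every edge $e$. Round $j$ has three steps.
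\begin{enumerate}
\item Let $\mu_j(e)=y_j(e)/\sum_{e'\in E}y_j(e')$.
\item For each $d\in D$, let $Q_j(d)$ be the output of Lemma~\ref{lem:light} for $\mu_j$ and $d$. Let
\[
 D_j(e)=\{d\in D\mid Q_j(d)\ne\bot\text{ and }Q_j(d)\text{ contains }e\}.
\]
\item Call $e$ \emph{busy} in round $j$ if $|D_j(e)|>|D|/\rho$. Set $y_{j+1}(e)=2y_j(e)$ if $e$ is busy, and $y_{j+1}(e)=y_j(e)$ otherwise.
\end{enumerate}
A round is \emph{good} for $F$ if no edge of $F$ is busy in it.

\begin{lemma}
\label{lem:good}
For every $F\subseteq E$ with $|F|\le f$, some round is good.
\end{lemma}

\begin{proof}
Let $B_j$ be the set of edges that are busy in round $j$. Double counting, with $\mu_j(\bot)=0$, gives
\[
 \mu_j(B_j)\cdot\frac{|D|}{\rho}\le\sum_{e\in E}\mu_j(e)\,|D_j(e)|=\sum_{d\in D}\mu_j(Q_j(d))\le2\theta|D| .
\]
Hence $\mu_j(B_j)\le 1/(4f)$. Round $j$ multiplies the sum of the $y$-values by $1+\mu_j(B_j)$, so
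\[
 \sum_{e\in E}y_{J+1}(e)\le m\Big(1+\frac1{4f}\Big)^J\le m\cdot2^{J/(2f)} .
\]
If no round is good, some $e\in F$ is busy in at least $J/f$ rounds, and $y_{J+1}(e)\ge2^{J/f}$. This implies $J\le2f\log m$, contrary to the choice of $J$. \qed
\end{proof}

The oracle is a rooted tree, the \emph{demand tree}. Each node has a non-empty set $D$ of demands and runs its own $J$ rounds on it, starting afresh from $y_1\equiv1$. The root has all $n(n-1)$ demands. For each round $j$, and each edge $e$ that is not busy in round $j$ and has $D_j(e)\neq\emptyset$, the node has a child $(j,e)$ with demand set $D_j(e)$. A node at depth $i$ has fewer than $n^2/\rho^i$ demands. All depths are therefore at most $h-1$.

For each round $j$, a node stores the following.
\begin{itemize}
\item For each $d\in D$, the walk $Q_j(d)$, its weight, and a dictionary of its edges.
\item For each edge on one of these walks, whether it is busy and, if not, a pointer to its child. All other edges are not busy.
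\item A net for $\mu_j$, with the endpoints and weights of its edges.
\end{itemize}
A demand of a node passes to at most $2nJ$ children. The demand sets at depth $i$ thus have total size at most $n^2(2nJ)^i$. It follows that the tree holds $n^{h+1}\cdot O(f\log n)^h$ walks. Apart from the nets, it takes space $n^{h+2}\cdot O(f\log n)^h$ and is built deterministically in time $n^{O(h)}$.

To obtain the nets, we draw $p$ independent edges from each measure $\mu$ in the tree. A fixed replacement path that is not $\mu$-light is missed with probability at most $e^{-\theta p}$. There are $n^{O(h)}$ measures and $n^{O(f)}$ replacement paths. By a union bound, for a suitable
\[
 p=O(\theta^{-1}(f+h)\log n)=\Otilde(f^2n^{2/h}),
\]
all samples are nets with probability $1-n^{-\Omega(1)}$. If $p\le n$, the nets fit into the space bound. If $p>n$, the claimed query time allows us to store only $G$ and run Dijkstra's algorithm.

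\subsection{Query Algorithm}
\label{subsec:query}

A query $(s,t,F)$ is answered in three steps.

First, we collect pivots, starting with a visit to the root. At each visited node $\nu$, let $j(\nu)$ be the first round that is good for $F$. We visit all existing children $(j(\nu),e)$ with $e\in F$. Let $X$ be the union, over all visited nodes $\nu$, of the nets of the rounds $j(\nu)$. The set $Y$ of \emph{pivots} consists of $s$, $t$, and the endpoints of the edges in $X$.

Second, we \emph{evaluate} every demand $d=(a,b)$ with $a,b\in Y$. The evaluation starts at the root. At a node $\nu$, it inspects $Q=Q_{j(\nu)}(d)$. If $Q=\bot$, it stops without a result. If $Q$ has no edge in $F$, it returns $Q$. Otherwise, it picks an edge $e\in F$ on $Q$ and moves to the child $(j(\nu),e)$. As the round is good, $e$ is not busy. So this child exists, has been visited, and contains $d$. The evaluation ends after at most $h$ nodes.

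Third, we build a graph $H$ on $Y$. It contains the edges of $X\setminus F$ and, for each demand $(a,b)$ whose evaluation returned a walk $Q$, an edge from $a$ to $b$ of weight $w(Q)$. The answer is $d_H(s,t)$.

\begin{lemma}
\label{lem:correct}
Let $u,v\in Y$ be such that $v$ is reachable from $u$ in $G-F$. Cut $P(u,v,F)$ at all its vertices in $Y$. Each piece is an edge of $X\setminus F$ or the walk returned by the evaluation of its endpoints. Consequently, $d_H(u,v)=d_{G-F}(u,v)$ for all $u,v\in Y$.
\end{lemma}

\begin{proof}
Let $P=P(a,b,F)$ be a piece. If $P$ contains an edge of $X$, then both endpoints of this edge are pivots, and $P$ is that edge.

Otherwise, $P$ is a replacement path that avoids all collected nets. Hence, for every visited node $\nu$, it is light for the measure of round $j(\nu)$. The evaluation of $(a,b)$ inspects only these rounds. By Lemma~\ref{lem:light}, it never encounters $\bot$, and every walk it inspects has length at most $|P|$. So it returns an $a$-$b$-walk $Q$ in $G-F$ with $|Q|\le|P|$. Since $P$ is the unique shortest such walk, $Q=P$.

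This shows $d_H(u,v)\le d_{G-F}(u,v)$. Conversely, every edge of $H$ represents a walk of the same weight in $G-F$. \qed
\end{proof}

We visit at most $hf^{h-1}$ nodes, and finding a good round takes time $\Otilde(fJ)=\Otilde(f^2)$ in each. If all nets have at most $p$ edges, then $|Y|=\Otilde(f^{h-1}p)$. One evaluation takes time $\Otilde(f)$, and Dijkstra's algorithm on $H$ takes time $O(|Y|^2)$. The query time is therefore
\begin{equation}
\label{eq:query}
 \Otilde(f^{h+1}+f^{2h-1}p^2).
\end{equation}
For the sampled nets, this is $\Otilde(f^{2h+3}n^{4/h})$, which proves the first part of Theorem~\ref{thm:basic}.

\begin{remark}
The walks are stored explicitly, so the oracle can also report a shortest route. It can handle $f$ edge insertions as well, and hence $f$ arbitrary weight changes. It suffices to add the endpoints of the new edges to $Y$ and the new edges to $H$, because the proof of Lemma~\ref{lem:correct} applies to any superset of the pivots.
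\end{remark}

\subsection{Derandomization}
\label{subsec:derand}

We first prove Theorem~\ref{thm:restoration}. Let $\A^*$ consist of all single edges and all walks in the demand tree that are paths. This family has the claimed size and is computed without randomness. For the analysis only, fix nets with $\Otilde(f^2n^{2/h})$ edges each; we have shown that they exist. By Lemma~\ref{lem:correct}, every $P(s,t,F)$ is a concatenation of fewer than $|Y|$ members of $\A^*$. Thus $\A^*$ is an $L^*$-basis for some $L^*=\Otilde(f^{h+1}n^{2/h})$, as claimed.

A basis allows us to compute nets without enumerating the replacement paths.

\begin{lemma}
\label{lem:net}
Given an $L$-basis $\A$ and a measure $\mu$, a net for $\mu$ with $O(f\rho L\log(2|\A|))$ edges can be computed deterministically in time $\poly(n,|\A|)$.
\end{lemma}

We keep the demand tree and apply Lemma~\ref{lem:net}, with the basis $\A^*$, to each of its measures. This takes time $n^{O(h)}$ and gives $p=\Otilde(f^{h+2}n^{4/h})$. As before, we may assume $p\le n$. By~\eqref{eq:query}, the query time is $\Otilde(f^{4h+3}n^{8/h})$. This completes the proof of Theorem~\ref{thm:basic}.

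\section{Space of Fixed Degree}
\label{sec:space}

We now prove Theorem~\ref{thm:main}. We change the demand tree in two ways. Its walks come from a better basis, and its children are shared among the edges.

\subsection{Bases with Few Traces}

Given walks $Q_1,\dots,Q_r$, the \emph{trace} of an edge $e$ is the set of those walks that contain $e$. An $L$-basis $\A$ has \emph{trace bound} $(K,\kappa)$ if, for every $r\ge1$ and any $r$ $(\A,L)$-walks, the edges of $G$ have at most $Kr^\kappa$ different traces.

\begin{lemma}
\label{lem:traces}
\begin{enumerate}
\item If $G$ is directed, then from any $L$-basis $\A$ one can select, in time $\poly(n,|\A|)$, a subfamily that is an $L$-basis with trace bound $(O(f^3L^3),3)$.
\item If $G$ is undirected, then its shortest paths and its edges form a $(2f{+}1)$-basis with trace bound $(O(f^2),2)$.
\end{enumerate}
\end{lemma}

The exponent $\kappa$ does not depend on $f$, and it will determine the degree of the space bound.

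\subsection{Preprocessing}

Let $\A$ be an $L$-basis with trace bound $(K,\kappa)$, where $\kappa\in\{2,3\}$. Each node runs the rounds of Section~\ref{subsec:preprocessing} with this basis and obtains its nets from Lemma~\ref{lem:net}. Its children come from the next lemma.

\begin{lemma}
\label{lem:cover}
Consider round $j$ of a node with demand set $D$. One can compute in time $\poly(n)$ a family $\C_j$ of non-empty subsets of $D$, each of size at most $|D|/\rho$, with
\[
 \sum_{C\in\C_j}|C|^\kappa=O(K\log^{\kappa+1}n)\cdot|D|^\kappa .
\]
For every edge $e$ that is not busy in round $j$, one also obtains a list of at most $2\log n$ members of $\C_j$ whose union contains $D_j(e)$.
\end{lemma}

The node gets one child for each round $j$ and each $C\in\C_j$, with demand set $C$. An edge with $D_j(e)\ne\emptyset$ that is not busy now points to all children in its list. The depth is still at most $h-1$.

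Let $\Phi_i$ be the sum of $|D|^\kappa$ over all nodes at depth $i$. We have $\Phi_0\le n^{2\kappa}$. Summing Lemma~\ref{lem:cover} over the $J$ rounds gives $\Phi_{i+1}\le\Lambda\Phi_i$ for some $\Lambda=\Theta(fK\log^{\kappa+2}n)$ with $\Lambda\ge2$. Provided that the nets have $O(n)$ edges, a node takes space $O(|D|\,Jn\log n)$. As $|D|\le|D|^\kappa$, the whole tree takes space
\begin{equation}
\label{eq:space}
 O(Jn\log n)\cdot\sum_{i<h}\Lambda^in^{2\kappa}=O(\Lambda^hn^{2\kappa+1}).
\end{equation}
The time to build it is larger by a factor $\poly(n,|\A|)$.

\subsection{Updated Query Algorithm}

At a visited node $\nu$, we now visit all children in the lists of the edges of $F$ for round $j(\nu)$. When the evaluation of $d$ finds an edge $e\in F$ on $Q_{j(\nu)}(d)$, it moves to a child in the list of $e$ that contains $d$. There is such a child because $d\in D_{j(\nu)}(e)$. The evaluation again stays among the visited nodes, so Lemma~\ref{lem:correct} holds with the same proof.

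At most $h(2f\log n)^{h-1}$ nodes are visited. With the nets of Lemma~\ref{lem:net}, the query time is
\begin{equation}
\label{eq:query2}
 (f\log n)^{O(h)}\cdot n^{4/h}L^2\log^2(2|\A|) .
\end{equation}

\begin{proof}[of Theorem~\ref{thm:main}]
Let $h=\lceil16/\delta\rceil$. Since $f\log n\ge2$, either hypothesis implies $\delta^{-2}\le c\log n$. So $h^2\le\log n$ if $c$ is small enough.

For a directed graph, we compute the basis $\A^*$ of Section~\ref{subsec:derand} with $h^2$ in place of $h$, and apply Lemma~\ref{lem:traces}. This takes time $n^{O(h^2)}$ and yields
\[
 |\A|=n^{O(h^2)},\qquad L=\Otilde(f^{h^2+1}n^{2/h^2}),\qquad K=O(f^3L^3),\qquad\kappa=3 .
\]
By~\eqref{eq:query2}, the query time is at most $n^{8/h}(f\log n)^{O(h^2)}$. By~\eqref{eq:space}, the space is at most $n^{7+6/h}(f\log n)^{O(h^3)}$. We have $8/h\le\delta/2$. The hypothesis gives $(f\log n)^{O(h^3)}\le n^{O(c\delta)}$, which is at most $n^{\delta/2}$ for small $c$. In particular, the nets have $O(n^\delta)$ edges, as was required for~\eqref{eq:space}. The preprocessing time is $n^{O(h^2)}=n^{O(1/\delta^2)}$.

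For an undirected graph, Lemma~\ref{lem:traces} gives $|\A|=O(n^2)$, $L\le2f+1$, $K=O(f^2)$, and $\kappa=2$. The query time is $n^{4/h}(f\log n)^{O(h)}$, and the space is $n^5(f\log n)^{O(h)}$. Here the weaker hypothesis already gives $(f\log n)^{O(h)}\le n^{\delta/2}$. The preprocessing time is $n^{O(1)}$. \qed
\end{proof}

\appendix

\section{Omitted Proofs}
\label{app:proofs}

\subsection{Proofs Omitted from Section~\ref{sec:basic}}

\begin{proof}[of Lemma~\ref{lem:light}]
Give each edge $e$ the integer \emph{price} $\lceil n\mu(e)/\theta\rceil\ge1$. The price of a walk is the sum over its edges, counted with multiplicity. A walk of price at most $2n$ has at most $2n$ edges and measure at most $2\theta$. Conversely, a $\mu$-light path has fewer than $n$ edges and hence price at most $2n$.

We output a shortest $(\A,L)$-walk from $a$ to $b$ of price at most $2n$, or $\bot$ if there is none. Every $\mu$-light replacement path from $a$ to $b$ is a candidate, because $\A$ is an $L$-basis. The walk is found by dynamic programming over the states $(v,i,x)$, where $v$ is the current vertex, $i\le L$ is the number of members of $\A$ used, and $x\le2n$ is the price paid. A transition appends one member of $\A$. \qed
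\end{proof}

\begin{proof}[of Lemma~\ref{lem:net}]
Let $\A'=\{A\in\A\mid\mu(A)>\theta/L\}$. A replacement path that is not $\mu$-light is a concatenation of at most $L$ members of $\A$, so it contains a member of $\A'$. It suffices to hit all paths in $\A'$.

An edge drawn from $\mu$ lies on any given one of them with probability more than $\theta/L$. So there is always an edge that hits at least a $\theta/L$ fraction of the paths not yet hit. Choosing such edges greedily, we finish after at most $1+(L/\theta)\ln|\A|$ steps. \qed
\end{proof}

\subsection{Proofs Omitted from Section~\ref{sec:space}}

\begin{proof}[of Lemma~\ref{lem:traces}, directed graphs]
We say that a path $Q'$ \emph{beats} a path $Q$ if $Q'$ has $f+1$ edge-disjoint subpaths $Q'[u..v]$ such that, for each of them, $u$ precedes $v$ on $Q$ and $|Q'[u..v]|<|Q[u..v]|$. This can be tested in polynomial time by interval scheduling. We discard every member of $\A$ that is beaten by some member of $\A$.

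A replacement path $P(s,t,F)$ is never beaten, since one of the $f+1$ subpaths would avoid $F$ and shorten it. The members of $\A$ that make up a replacement path are replacement paths themselves. Hence the remaining family is an $L$-basis. It has the following property.
\begin{quote}
$(\ast)$ If distinct vertices $v_0,\dots,v_{2f+1}$ appear in this order on two remaining paths $Q$ and $Q'$, then $Q[v_{i-1}..v_i]=Q'[v_{i-1}..v_i]$ for some $i$.
\end{quote}
Otherwise, the subpaths would differ in length for all $2f+1$ indices. One of the two paths would be shorter for $f+1$ of them and would beat the other.

We show that any $r$ remaining paths give $O(f^3r^3)$ traces. This suffices, because the trace of an edge on $r$ walks is determined by its trace on the at most $rL$ paths that form them. Fix $r$ remaining paths, and let $\tr(e)$ be the trace of $e$.

\emph{Blocks.} Let $(Q,Q')$ be an ordered pair of the fixed paths, possibly equal. Its \emph{blocks} are the connected components formed by the edges common to $Q$ and $Q'$. They are vertex-disjoint subpaths of both paths. For a block $B$, let $\In(B)$ be the trace of its first edge. Let $\Out(B)=\tr(e')\cap\tr(e)$, where $e'$ is the last edge of $B$ and $e$ is the next edge of $Q$. If $Q$ ends with $e'$, let $\Out(B)=\emptyset$.

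Every non-empty trace $T$ equals $\In(B)$ or $\Out(B)$ for a block $B$ of some pair. To see this, take $Q\in T$ and the first edge $e$ on $Q$ with $\tr(e)=T$. If $Q$ starts with $e$, then $T=\In(B)$ for the only block of $(Q,Q)$. Otherwise, let $e'$ be the edge before $e$ on $Q$, so that $\tr(e')\ne T$. If there is a $Q'\in T\setminus\tr(e')$, then $e$ is the first edge of a block $B$ of $(Q,Q')$, and $T=\In(B)$. If not, then $T\subsetneq\tr(e')$, and we take $Q'\in\tr(e')\setminus T$. Now $e'$ is the last edge of a block $B$ of $(Q,Q')$, and $T=\Out(B)$.

\emph{Reversed sequences.} Fix a pair $(Q,Q')$. No $2f+2$ blocks appear in the same order on both paths, as their first vertices would violate $(\ast)$. Label each block with the largest number of blocks in a sequence that ends with it and appears in the same order on both paths. Blocks with equal labels appear in opposite orders. This partitions the blocks into at most $2f+1$ sequences, each traversed forwards by $Q$ and backwards by $Q'$.

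\emph{Changes along a sequence.} Let $B_1,\dots,B_z$ be one of these sequences, let $R$ be one of the $r$ paths, and let $\varphi\in\{\In,\Out\}$. We claim that the indices $k$ with $R\in\varphi(B_k)$ form at most $(2f+1)^2$ maximal intervals.

Suppose there are more. Choose one block from each interval. Mark its first vertex if $\varphi=\In$, and its last vertex if $\varphi=\Out$. The marked vertices lie on $R$, $Q$, and $Q'$. By the Erd\H{o}s--Szekeres theorem~\cite{ES35}, every sequence of more than $(2f+1)^2$ distinct numbers has a monotone subsequence with $2f+2$ terms. So there are marked vertices $v_0,\dots,v_{2f+1}$ that appear in this order on $R$ and on some $Q^*\in\{Q,Q'\}$.

Consider any $i\in\{1,\dots,2f+1\}$. Between the blocks of $v_{i-1}$ and $v_i$, the sequence has a block $B$ with $R\notin\varphi(B)$. This block lies on $Q^*[v_{i-1}..v_i]$. There are three cases.
\begin{itemize}
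\item If $\varphi=\In$, then $R$ misses the first edge of $B$.
\item If $\varphi=\Out$ and $Q^*=Q$, then $Q[v_{i-1}..v_i]$ contains the last edge of $B$ and the next edge of $Q$. The path $R$ misses one of them.
\item If $\varphi=\Out$ and $Q^*=Q'$, then $R$ leaves $v_{i-1}$ along the edge of $Q$. This edge is not on $Q'$, because $v_{i-1}$ is the last vertex of a block.
\end{itemize}
In every case $R[v_{i-1}..v_i]\ne Q^*[v_{i-1}..v_i]$. This contradicts $(\ast)$ and proves the claim.

As $k$ increases, each of the $r$ paths thus enters or leaves $\varphi(B_k)$ only $O(f^2)$ times. So $\varphi$ takes $O(f^2r)$ values on the sequence. There are $r^2$ pairs, at most $2f+1$ sequences per pair, and two choices of $\varphi$. The number of traces is $O(f^3r^3)$. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:traces}, undirected graphs]
Afek et al.~\cite[Theorem~2]{ABKCM02} prove the following for undirected graphs with positive edge lengths. After at most $f$ edges fail, any two vertices that are still connected have a shortest path that consists of at most $f+1$ shortest paths of $G$ and at most $f$ further edges. Our shortest paths are unique, so the family is a $(2f{+}1)$-basis.

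By uniqueness, the common edges of two members form a single, possibly empty, subpath of each. Given $r$ members, the trace therefore changes at most $2r$ times along each of them. So there are at most $r(2r+1)+1$ traces. For $r$ walks, which consist of at most $(2f+1)r$ members, this gives $O(f^2r^2)$ traces. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:cover}]
Let $N=|D|$. Let $\Sets_0$ consist of $\emptyset$ and the sets $D_j(e)$ of all edges $e$ that are not busy. It has at most $m+1$ members, each of size at most $N/\rho$. If $N<\rho$, they are all empty and we take $\C_j=\emptyset$. Otherwise, let $I$ be the least integer with $2^I>N/\rho$. Then $1\le I\le2\log n$.

The \emph{distance} of two sets is the size of their symmetric difference. For $i=1,\dots,I$, greedily choose a maximal subfamily $\Sets_i\subseteq\Sets_{i-1}$ that contains $\emptyset$ and has pairwise distances at least $2^i$. Then $\Sets_I=\{\emptyset\}$. By maximality, for $i<I$, each $S\in\Sets_i$ has a set $\pi_i(S)\in\Sets_{i+1}$ at distance less than $2^{i+1}$. Let $\C_j$ consist of the non-empty sets
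\[
 S\setminus\pi_i(S)\qquad\text{for } 0\le i<I\text{ and }S\in\Sets_i .
\]
Such a set has size at most $\min\{N/\rho,\,2^{i+1}\}$.

For an edge $e$ that is not busy, put $S_0=D_j(e)$ and $S_{i+1}=\pi_i(S_i)$. Its list consists of the non-empty sets among $S_i\setminus S_{i+1}$ for $0\le i<I$. These cover $S_0$, because $S_I=\emptyset$.

It remains to bound $|\Sets_i|$ for $0\le i<I$. Draw $r=\lceil(2N/2^i)\ln(m+1)\rceil$ demands from $D$ uniformly and independently. Two different members of $\Sets_i$ agree on the sample with probability at most $(1-2^i/N)^r\le(m+1)^{-2}$. Hence there is a sample on which all members of $\Sets_i$ differ. The restriction of $D_j(e)$ to this sample is determined by the trace of $e$ on the at most $r$ walks $Q_j(d)$ of the sampled demands. As $2^i\le N$, we obtain
\[
 |\Sets_i|\le Kr^\kappa+1=O(K\log^\kappa n)\cdot(N/2^i)^\kappa .
\]
Therefore,
\[
 \sum_{C\in\C_j}|C|^\kappa\le\sum_{i<I}|\Sets_i|\cdot2^{(i+1)\kappa}=O(K\log^{\kappa+1}n)\cdot N^\kappa ,
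\]
as claimed. \qed
\end{proof}

\end{document}
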